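# Binary search trees after many random insertions and deletions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic distances in a binary search tree with $n$ keys after a long sequence of random deletions and insertions. With the standard deletion algorithm, the average depth is asymptotic to $\sqrt{2n/(9\pi)}$, as conjectured by Culberson and Munro. With symmetric deletion, it is asymptotic to $(3\sqrt3/\pi)\log n$. This is less than the $2\log n$ of a tree built by insertions alone, which explains Eppinger's experiments of 1983. Every fixed left–right bias gives depth of order $\sqrt n$. In each case we also find the size of the subtree spanned by $p$ random nodes.

## 1. Introduction

Panholzer and Prodinger [12] showed that the subtree spanned by $p$ random nodes of a random binary search tree has size about $2p\log n$, with Gaussian fluctuations. Like most of the average-case theory, this concerns trees built by insertions only. We treat trees that also undergo deletions.

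**Model.** Start with $n$ independent uniform keys in $(0,1)$, stored in an arbitrary binary search tree. An *update* deletes a uniformly chosen key and then inserts a new uniform key as a leaf. At each deletion an independent coin shows "right" with probability $q$ and "left" otherwise. We consider both classical deletion rules.

- **Rule H** (Hibbard). Suppose the coin shows right. If the key's node has no right child, splice the node out. Otherwise move the successor key into this node and splice out the successor's old node. If the coin shows left, use the mirror image.
- **Rule K** (the usual textbook variant). If the node has at most one child, splice it out. Otherwise use Rule H.

The standard algorithms have $q=1$, and symmetric deletion has $q=1/2$. By reflection we may assume $q\ge 1/2$.

**Previous results.** Hibbard [7] proved that one random deletion preserves the law of the shape of a random tree. Knott [9] found that this fails once insertions follow. Jonassen and Knuth [8] solved the case of three keys.

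Eppinger's simulations [5] showed that standard deletion eventually makes large trees worse than random. They also showed that alternating left and right deletions lowers the path length to about 88% of its random value.

Culberson and Munro [4] proved that the average depth is $\Theta(\sqrt n)$ in a different model, where the deleted key itself is reinserted. For the model above with $q=1$, they conjectured that it is asymptotic to $\sqrt{2n/(9\pi)}$; see [3] and [10, §6.2.2]. Culberson and Evans [2] gave evidence that even slight asymmetry causes degeneration. Knuth [10, §6.2.2] records the symmetric case as unexplained, and Panny [13] surveys the history. To my knowledge, not even the order of the average depth had been proved in either case.

**New results.** Consider the tree after $N$ updates. Let $d(y)$ be the depth of the key $y$, and let $I_n=\sum_y d(y)$. For fixed $p\ge2$, let $Y_{n,p}$ be the size of the subtree spanned by $p$ uniformly chosen nodes. Both theorems hold for both rules as $n\to\infty$, uniformly in the initial tree and in the stated range of $N$.

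**Theorem 1.** *Let $1/2<q\le1$. There are constants $v,\sigma>0$ depending only on $q$, with $v=1$ and $\sigma^2=2$ when $q=1$, such that the following holds. Put $c=2\sqrt{v/(\pi\sigma^2)}$. If $N\ge n^2/v$, then*
$$\mathbb E\max_y\big|d(y)-c\sqrt n\,(1-\sqrt y)\big|=o(\sqrt n),$$
*and the largest distance from a node to the left spine has mean $o(\sqrt n)$. Consequently*
$$\frac{\text{height}}{\sqrt n}\xrightarrow{L^1}c,\qquad \frac{I_n}{n^{3/2}}\xrightarrow{L^1}\frac c3,\qquad \frac{Y_{n,p}}{\sqrt n}\xrightarrow{d}c\Big(\max_{i\le p}\sqrt{U_i}-\min_{i\le p}\sqrt{U_i}\Big),$$
*where the $U_i$ are independent and uniform on $(0,1)$. For $q=1$ we have $c/3=\sqrt{2/(9\pi)}$.*

**Theorem 2.** *Let $q=1/2$, or let left and right strictly alternate. Put $\kappa=3\sqrt3/\pi=1.6539\ldots$. If $N\ge n^3$ and $y$ is a uniformly chosen key, then*
$$\frac{d(y)}{\log n}\xrightarrow{L^1}\kappa,\qquad \frac{I_n}{n\log n}\xrightarrow{L^1}\kappa,\qquad \frac{Y_{n,p}}{\log n}\xrightarrow{L^1}p\kappa .$$

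Thus the ratio that Eppinger measured on finite trees tends to $\kappa/2=0.8269\ldots$.

**Method.** We follow a node as its key is overwritten, an idea of Culberson and Munro. The nodes perform coalescing walks in the changing environment of keys. We show that these walks converge to coalescing Brownian motions, and we count the surviving nodes at every scale.

We use the martingale functional central limit theorem and the Burkholder–Rosenthal inequality [6]. The latter states that, for $k\ge 2$,
$$\big\|\max_j|M_j-M_0|\big\|_k\le C_k\big(\|V^{1/2}\|_k+\|\max_j|\Delta M_j|\|_k\big),\tag{1}$$
where $V$ is the sum of the conditional variances of the increments. The facts we need about the Brownian web are stated in Section 7. Strict alternation is deferred to Section 8.

## 2. Nodes as coalescing walks

Multiply all keys by $n$ and perform the $j$th update at time $j/n$. Keys then have density 1 and are deleted at rate 1. The final time is $T=N/n$, and all times are rounded to this grid. The key set $\eta_s$ is a stationary process. Extend it periodically to $\mathbb R$, so that its law is also translation invariant.

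The *age* of a node is the time since its creation. It is unaffected when the node's key is overwritten. Give the initial nodes distinct positive ages, with parents older than children. Updates preserve this order, so the tree is the Cartesian tree [16] of the keys and their ages:

> A key $y$ is on the search path of a point $x$ if and only if $y$ is the oldest key in the closed interval between $x$ and $y$.

Put sentinels of infinite age at $0$ and $n$. A key has no right child exactly when its right neighbour is older, and likewise on the left. So Rule H acts as follows. Of the nodes of the deleted key and of its neighbour on the coin's side, the older goes to that neighbour and the younger is destroyed.

Rule K differs only when the neighbour on the coin's side is younger than the deleted key and the other neighbour is older. Then the other side is used, and the deleted key's node is destroyed. Call this a *reversal*.

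A *path* stays on a key of the periodic configuration until that key is deleted. It then moves to a neighbouring key, before the insertion. A *walk* is a path that always follows the coin. A *lineage* is a path that follows the side actually used until it first leaves $(0,n)$, and follows the coin afterwards. Three facts are immediate.

- Walks do not cross, and they stay together after meeting.
- As long as a node exists, its key follows a walk inside $(0,n)$.
- Until it leaves $(0,n)$, a lineage occupies nodes that existed when it started. Each of its reversals destroys one such node.

For $t\le T$, let $\xi_t$ be the set of positions at time $T$ of all walks started at time $T-t$. Let $\zeta_t\subset(0,n)$ be the set of keys of age at least $t$ at time $T$. Then $\zeta_t\subset\xi_t$. A lineage that starts at time $T-t$ and stays in $(0,n)$ ends in $\zeta_t$.

## 3. A walk forgets its environment

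In Sections 3–5, $t$ is a large parameter with $t\le n^2/\log n$. Estimates are uniform in $n$, and $o(1)$ refers to $t\to\infty$. We place the origins of time and space wherever convenient. Paths start within distance $t^{O(1)}$ of the origin.

Put $\ell=\lceil\log^3t\rceil$, and write $\tilde O(f)$ for $O(f\ell^{O(1)})$. A quantity is *negligible* if it is $O(t^{-A})$ for every $A$. An event holds *w.o.p.* (with overwhelming probability) if its complement has negligible probability. A probability is *substantial* if it is at least $\ell^{-O(1)}$.

A configuration is *good* if, for every $r\ge t$, each subinterval of $[-r,r]$ of length $\log^2r$ contains between $\frac12\log^2r$ and $2\log^2r$ keys. This is automatic when $\log^2r\ge n$.

**Lemma 3.** *Start from the stationary law or from a good configuration.*

*(a) W.o.p., $\eta_s$ is good for all $4\le s\le t^2$, and in the stationary case for all $0\le s\le t^2$.*

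*(b) Let $t\le r\le n^{O(1)}$, and cut $[-r,r]$ into intervals of length $\log^2r$. The following holds outside an event of probability $O(r^{-A})$, for every $A$. For each integer $0\le i\le r$, each interval contains a key present throughout $[i,i+1]$, and it sees $O(\log^2r)$ keys during that time.*

*Proof.* Condition on the number $j$ of initial keys deleted by a given time. The survivors form a uniform subset of the initial keys, and the other $j$ keys are independent and uniform. So the count in an interval is a hypergeometric variable plus a binomial variable.

Except with probability $e^{-\Omega(n)}$, we have $j\ge0.9n$ from time 4 on. With the same error, the keys surviving a given unit of time form a uniform subset of size at least $n/3$. Chernoff bounds therefore give failure probability $e^{-\Omega(\log^2r)}$ for one interval at one time.

Take a union bound over a grid of intervals and over times. For (a), a count can first leave its allowed range only from the edge of that range. From there, the next update changes it with probability $O(n^{-1}\log^2r)$. This cancels the factor $n$ in the number of updates. ∎

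A path cannot pass a key that is not deleted. Hence w.o.p., up to time $t^2$, paths make at most $\ell$ jumps and move at most $\ell$ per unit of time. Part (b) for larger $r$, with the trivial bound $n^2$ per unit of time, shows that each moment of the displacement is $t^{O(1)}$. We may therefore discard negligible events inside expectations, and we do so without comment.

**The Poisson model.** In this model on $\mathbb R$, keys are born at rate 1 per unit length and die independently at rate 1, with the same coins. The bounds above hold for it too.

The restriction of our process to a union of arcs of total length $w\ge\ell$ is a Markov chain. When the arcs hold $j$ keys, one step differs from the Poisson model run for time $1/n$ by $O((j+w)^2/n^2)$ in total variation. Thus, for $w$ and $s\geq 1$ polynomial in $t$:

**(P)** *From a good start, the two restricted processes can be coupled to agree for time $s$, except with probability $\tilde O(sw^2/n)$.*

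Put $R=t^{1/20}$. For $s,w=O(R)$ the error in (P) is $O(t^{-1/3})$.

The *view* of a walk is the configuration within distance $R$ of it, translated so that the walk is at 0. Let $\Pi$ be the law of a unit Poisson process on $[-R,R]$ with a point added at 0.

**Lemma 4.** *For each fixed $a\ge1$ there are an integer $s_a\in[\ell,2\ell]$ and a substantial $\beta_a$ with the following property. From any good start, the law of the view at time $s_a$ dominates $\beta_a$ times a probability measure within total variation distance $\ell^{-a}$ of $\Pi$.*

*Proof.* By (P) we may work in the Poisson model. Let $W$ be the interval of radius $2\ell^2$ around the starting point. W.o.p. the walk stays in $W$ until time $\ell$, and $W$ then holds at most $\ell^3$ keys. This event depends only on the history in $W$, and we condition on such a history.

Condition also on the walk's key surviving a further time $u=\lceil(a+4)\log\ell\rceil$. This has probability $e^{-u}$. By time $\ell+u$, the other keys that were in $W$ at time $\ell$ have died, except with probability $\ell^3e^{-u}$. W.o.p. the initial keys in the rest of the view have died too.

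The remaining keys form a Poisson process of intensity $1-e^{-u}$ in $W$ and $1-e^{-\ell-u}$ outside $W$. So the conditional law of the view is within $O(\ell^{-a-1})$ of $\Pi$. Take $s_a=\ell+u$ and $\beta_a=e^{-u}/2$. ∎

**Lemma 5.** *There is an integer $m=\tilde O(1)$ such that, for walks $X$ from any two good starts, the laws of $(X_{m+s}-X_m)_{0\le s\le t^{1/50}}$ differ negligibly in total variation.*

*Proof.* By Lemma 4, the two views at time $s_1$ can be made equal with probability at least $\beta_1/2$. Make up to $\lceil\ell/\beta_1\rceil$ such attempts, and let $m$ be their total duration. By Lemma 3(a), w.o.p. all attempts start from good configurations, and so w.o.p. one succeeds.

After a success, evolve the two windows of radius $R$ identically. W.o.p. the walks stay in these windows for the remaining time. ∎

Fix a good start and put $v_*=\mathbb E(X_{m+1}-X_m)$. If $q=1/2$, reflection and Lemma 5 show that this number is negligible, and we put $v_*=0$ instead.

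Now apply the Markov property at time $s-m$. For $m+4\le s\le t^2$ and $0\le u\le1$, the mean of $X_{s+u}-X_s$ is independent of $s$ and of the good start, up to a negligible error. For $s\le t^2/2$ define
$$h_s(x,\eta)=\mathbb E_{x,\eta}X_{t^2-s}-v_*(t^2-s).$$
We abbreviate $h_s(X_s,\eta_s)$ to $h(X_s)$. This function has three properties.

- **(h1)** It is nondecreasing in $x$, and $M_s=h(X_s)-v_*s$ is a martingale for every walk $X$.
- **(h2)** For good $\eta$, we have $h_s(x,\eta)=x+\tilde O(1)$.
- **(h3)** For good $\eta$, we have $h_s(x,\eta)=g(x,\eta)+c_s+o(1)$, where $c_s$ does not depend on $(x,\eta)$.

To define $g$, put $L=(m+5)\ell$. Then $g(x,\eta)-x$ is the expected displacement in time $m+4$ in the Poisson model, counted as zero if the walk leaves $[x-L,x+L]$. Thus $|g(x,\eta)-x|\le L$, and $g(x,\eta)$ depends only on the keys in $[x-L,x+L]$. If $q=1$, it depends only on those in $[x,x+L]$.

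Property (h1) follows from non-crossing and the Markov property. Properties (h2) and (h3) follow by summing the mean increments after time $m+4$, and using the displacement bound and (P) before that time.

**Lemma 6.** *From a good state, each of the following happens within time $3\ell$ with substantial probability.*

*(a) If $q<1$: the martingale $M$ makes a jump of absolute size at least $1/10$.*

*(b) If $q<1$: the walk's key is deleted, and the values of $h^{\rm sym}$ at the two possible destinations differ by at least $1/5$. Here $h^{\rm sym}$ is the function $h$ for $q=1/2$.*

*(c) For any $q$, and walks starting with $0\le X'-X\le t^{1/3}$: the walks coalesce, or $h(X')-h(X)$ makes a jump of absolute size at least $1/10$.*

*Proof.* Let $\omega$ be a unit Poisson process, and let $y_-<0<y_+$ be its points adjacent to 0.

Suppose $q<1$. With probability at least $1/2$, the interval $[0,8L]$ contains at most $16L$ points, its extreme points are at least $6L$ apart, and all gaps between its points exceed $L^{-2}$. Then $g(\cdot,\omega)$ rises by at least $4L$ across these points, so it rises by at least $1/4$ across one gap. By translation invariance,
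$$\mathbb P\big(g(y_+,\omega)-g(y_-,\omega)\ge\tfrac14,\ |y_\pm|\le8L\big)\ge L^{-3}/16 .$$
By Lemma 4 with $a$ large, the view at time $s_a$, without its point at 0, lies in this event with substantial probability.

Given this, the following also has substantial probability. The next update affecting the $10L$-neighbourhood of $X$ occurs within unit time, deletes the key of $X$, and inserts the new key farther than $10L$ from $X$ and $X'$.

By (h3), the two coin outcomes then give values of $h(X)$ that differ by at least $1/4-o(1)$. They give the same value of $h(X')$, unless the walks have already coalesced. Each outcome has probability at least $1-q$, which proves (a) and (c). The same argument with the function $g$ for $q=1/2$ proves (b).

Suppose $q=1$. Both $0$ and $y_+$ see a Poisson process to their right. So $g(y_+,\omega)-g(0,\omega\cup\{0\})$ has mean $\mathbb Ey_+=1$ and second moment $O(L^2)$. It is therefore at least $1/2$ with substantial probability. Use the same kind of update as before. It raises $g(X)$ by at least $1/2$. If $X'\neq X$, it leaves $g(X')$ unchanged, because the deleted key is to the left of $X'$. This proves (c). ∎

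## 4. The Brownian limit

**Proposition 7.** *There are constants $v$ and $\sigma>0$, depending only on $q$, such that $v_*\to v$. We have $v>0$ if $q>1/2$, and $(v,\sigma^2)=(1,2)$ if $q=1$. For fixed $C$, the following hold uniformly over good starts.*

*(a) For $u\le Ct$ and $k\ge2$,*
$$\big\|\sup_{s\le u}|X_s-X_0-v_*s|\big\|_k\le C_k(\sqrt u+t^{1/40}).$$

*(b) Start finitely many walks $X^i$ at deterministic times $s_i$, from the first keys at or to the right of points $x_i$. Suppose that $s_i/t$ and $(x_i-v_*s_i)/\sqrt t$ converge. Then the processes $(X^i_{st}-v_*st)/(\sigma\sqrt t)$, $s\le C$, converge to coalescing standard Brownian motions, jointly with their coalescence times. If one of two such families is translated by $z$, where $\operatorname{dist}(z,n\mathbb Z)/\sqrt t\to\infty$, then the two families have independent limits.*

*(c) Two walks at distance $d$ fail to coalesce by time $t$ with probability at most $d/\sqrt{\pi\sigma^2t}+o(1)$, uniformly in $d$.*

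*Proof.* **The constants.** Let $X^\circ$ be the walk in the Poisson model, started from a Poisson configuration with a key added at 0. Let $\mu(s)$ and $\varsigma(s)$ be the mean and standard deviation of $X^\circ_s$.

W.o.p. a Poisson configuration on $[-R,R]$ extends to a good configuration, by placing the remaining keys uniformly. Let $b\in[t^{1/200},t^{1/50}]$ be an integer. By Lemma 5 and (P), the laws of $X_b-X_m$ and $X^\circ_b-X^\circ_m$ differ by $O(t^{-1/3})$. Both variables are $\tilde O(b)$ w.o.p. With (h2), this gives, from every good start,
$$\mu(b)=v_*b+\tilde O(1),\qquad \|M_b-M_0\|_2=\varsigma(b)+\tilde O(1).\tag{2}$$

Temporarily take $n=t^{10}$. Then (P), on the window $[-t^2,t^2]$, compares the whole walk up to time $t$ with $X^\circ$. So (2) also holds with $t$ in place of $b$, for a start that is Poisson on this window. Orthogonality of martingale increments gives
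$$\varsigma(t)=\sqrt{t/b}\,\big(\varsigma(b)+\tilde O(1)\big)+\tilde O(b).$$
Hence $f(t)-f(b)=\tilde O(b^{-1/2})$, both for $f(s)=\mu(s)/s$ and for $f(s)=\varsigma(s)/\sqrt s$.

The choice $b=\lfloor t^{1/50}\rfloor$ is allowed at every scale in $[t,t^2]$. Iterating shows that both functions converge at a polynomial rate. Call the limits $v$ and $\sigma$. By (2), $v_*\to v$ uniformly in $n$.

Let $q<1$. Lemma 6(a), applied in successive periods of length $3\ell$, gives $\varsigma(t)^2\ge t\ell^{-O(1)}$. The polynomial rate of convergence then forces $\sigma>0$.

If also $q>1/2$, then $h^{\rm sym}(X)$ is a submartingale. Indeed, at a deletion of the walk's key, the bias adds $q-\frac12$ times the nonnegative difference between the values at the two destinations. Lemma 6(b) and (h2) give $\mu(t)\ge t\ell^{-O(1)}$, and so $v>0$.

If $q=1$, the keys to the right of $X^\circ$ are independent of its past. So $X^\circ$ jumps at rate 1 by independent standard exponential amounts. This gives $v=1$ and $\sigma^2=2$.

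**Part (a).** From now on, cut time into *blocks* of length $B=\lfloor t^{1/50}\rfloor$. W.o.p. the block increments of $M$ are $\tilde O(B)$, and by (2) their conditional variances are $(\sigma^2+o(1))B$. Now (1) and (h2) give (a). The martingale central limit theorem shows that each rescaled walk converges to Brownian motion.

**Close walks coalesce.** We claim that two walks within distance $t^{1/10}$, in a good state, coalesce within time $\sqrt t$ with probability $1-o(1)$.

Wait four time units, after which the configuration is always good w.o.p. The process $D=h(X')-h(X)$ is a nonnegative martingale with mean $O(t^{1/10})$. Stop it at the first time $\tau$ at which the walks coalesce, or $D\ge t^{1/5}$, or time $\sqrt t$ is reached.

The second alternative has probability $O(t^{-1/10})$. Also $D_\tau\le2t^{1/5}$ w.o.p., so the expected sum of squared increments up to $\tau$ is $O(t^{2/5})$. By Lemma 6(c), each period of length $3\ell$ starting before $\tau$ has a substantial chance of containing $\tau$ or a jump of size at least $1/10$. Hence $\mathbb E\tau=\tilde O(t^{2/5})$, which proves the claim.

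**Parts (b) and (c).** Suppose two walks begin a block at distance at least $t^{1/10}$ modulo $n$. By (P), their displacements in that block are independent up to an error $O(t^{-1/3})$ in total variation. Their martingale increments therefore have conditional covariance $o(B)$. After coalescence, the covariance equals the variance. By the claim, the remaining blocks occupy time $o(t)$ in probability.

Take a subsequential limit $(W_i,\tau_{ij})$ of the rescaled walks and coalescence times. Part (a) gives uniform integrability. So the $W_i$ are continuous martingales with
$$d\langle W_i\rangle=ds,\qquad d\langle W_i,W_j\rangle=\mathbf 1_{\{s>\tau_{ij}\}}\,ds .$$
The difference $W_i-W_j$ is a Brownian motion until $\tau_{ij}$ and vanishes afterwards. It never changes sign, so $\tau_{ij}$ is the first meeting time. Lévy's characterization, applied between successive starting and meeting times, identifies the limit as coalescing Brownian motions. For distant families all cross brackets vanish, which gives independence.

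Finally, a Brownian motion of variance $2\sigma^2$ per unit time, started at $d$, avoids 0 until time $t$ with probability at most $d/\sqrt{\pi\sigma^2t}$. So (c) follows from (b) along subsequences on which $d/\sqrt t$ converges. It is trivial when $d/\sqrt t$ is large. ∎

## 5. Counting old nodes

**Lemma 8.** *For $1\le t\le n^2/\log n$ and every interval $I$,*
$$\big\||\xi_t\cap I|\big\|_k\le C_k\Big(1+\frac{|I|}{\sqrt t}\Big),\qquad \mathbb E|\xi_t\cap I|\le(1+o(1))\frac{|I|}{\sqrt{\pi\sigma^2t}} .$$

*Proof.* Let $f(t)$ be the $L^k$ norm of $|\xi_t\cap[0,\sqrt t]|$. It is bounded for bounded $t$. We show that $f(2t)\le C+f(t)/2$ for large $t$, which gives the first estimate.

Consider the walks started at time $T-2t$. At time $T-t$, let $\nu_j$ be the number of their distinct positions in $[j\sqrt t,(j+1)\sqrt t)-v_*t$. Then $\|\nu_j\|_k=f(t)$. Condition on the past at this time.

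By non-crossing and Proposition 7(a), w.o.p. no walk from an interval with $|j|>t$ ends in $[0,\sqrt{2t}]$. For $J<|j|\le t$, the conditional probability that some walk from interval $j$ does so is $O(|j|^{-2k})$. These intervals contribute $O(f(t)/J)$ to $f(2t)$.

Now let $|j|\le J$. At most $1/\delta$ of the gaps between the $\nu_j$ points exceed $\delta\sqrt t$. Let $F_j$ be the number of shorter gaps that have not closed by time $T$. The walks from interval $j$ have at most $1+1/\delta+F_j$ endpoints. By Proposition 7(c),
$$\mathbb E[F_j^k\mid\text{past}]\le\nu_j^{k-1}\,\mathbb E[F_j\mid\text{past}]\le(C\delta+o(1))\nu_j^k .$$
Therefore
$$f(2t)\le(2J+1)\big(1+1/\delta+(C\delta+o(1))^{1/k}f(t)\big)+Cf(t)/J+o(1).$$
Choose $J$ large and then $\delta$ small.

For the second estimate we restart after a short time, as in [11]. After time $\varepsilon t$, the expected number of distinct walks per period is $O(n/\sqrt{\varepsilon t})$. Their gaps sum to $n$. Apply Proposition 7(c) to each gap, with the origin at a nearby integer. The expected number of gaps per period still open at time $T$ is at most
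$$\frac n{\sqrt{\pi\sigma^2(1-\varepsilon)t}}+o\Big(\frac n{\sqrt{\varepsilon t}}\Big).$$
Use translation invariance and let $\varepsilon\to0$. ∎

The next lemma shows that reversals have no effect at the diffusive scale.

**Lemma 9.** *Start a lineage $\Lambda$ and a walk $X$ at a deterministic time, from the first key to the right of a deterministic point $x$. For elapsed time $u\le Ct$,*
$$\big\|\sup_{s\le u}|\Lambda_s-x-v_*s|\big\|_k\le C_k(\sqrt u+t^{0.44}),\qquad \mathbb E|\Lambda_u-X_u|=O(t^{0.44}).$$

*Proof.* Let $\rho$ be the first block boundary at which $|\Lambda_s-x-v_*s|>t^{0.55}$. We count the reversals of $\Lambda$ before $\min(\rho,Ct)$. W.o.p. there are $\tilde O(t^{1/3})$ of them before time $t^{1/3}$.

Each later reversal destroys a different node that existed at the start. At time $t^{1/3}$, these nodes occupied distinct endpoints of walks of duration $t^{1/3}$. By non-crossing and Proposition 7(a), w.o.p. they were then within $3t^{0.55}$ of $x+v_*t^{1/3}$. Since $0.55-1/6<0.39$, Lemma 8 and Markov's inequality show that w.o.p. there are at most $t^{0.39}$ such endpoints. So w.o.p. at most $t^{0.4}$ of the blocks considered contain a reversal.

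In each block, take the increment of $M$ for the walk started from the position of $\Lambda$ at the beginning of that block. These increments sum to a martingale $M'$, which obeys the bound of Proposition 7(a) by the same proof. The block increments of $h(\Lambda_s)-v_*s$ equal those of $M'$, apart from an error $\tilde O(B)$ in blocks with a reversal. Hence, w.o.p., at block boundaries up to $\min(\rho,Ct)$,
$$\Lambda_s-x-v_*s=M'_s+O(t^{0.43}).$$
As $\max|M'|\le t^{0.51}$ w.o.p., we have $\rho>Ct$ w.o.p. The first estimate follows.

For two walks, the difference of their $h$-values is a martingale of constant sign. So in one block, $\mathbb E|h(\Lambda)-h(X)|$ increases by at most $\tilde O(B)$ times the probability of a reversal, plus a negligible term. Summing over the blocks and using (h2) gives the second estimate. ∎

## 6. Proof of Theorem 1

Take $t=n$, and recall that $T\ge n/v$. Two facts hold w.o.p.

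**(F1)** *For every integer $0\le s\le n/v$, each subinterval of $(v_*s,n)$ of length $n^{0.52}$ meets $\zeta_s$. Moreover, $\zeta_s$ has no point below $v_*s-n^{0.52}$.*

Indeed, apply Lemma 9 and a union bound over integers $x$ and $s$. After time $u$, a lineage started next to $x$ at time $T-s$ is within $n^{0.001}(\sqrt u+n^{0.44})$ of $x+v_*u$. If $x\ge n^{0.45}$ and $x+v_*s\le n-n^{0.51}$, it therefore stays in $(0,n)$ and ends in $\zeta_s$. This gives the first statement. For the second, no point of $\zeta_s$ lies to the left of the walk started from the smallest key at time $T-s$.

**(F2)** *Every downward path in the tree has at most $n^{0.45}$ keys in any one interval of length $n^{0.6}$.*

By Lemma 8, such an interval contains at most $n^{0.44}$ keys of age at least $n^{1/3}$. The younger keys on a downward path lie in a single gap of $\zeta_{n^{1/3}}\cup\{0,n\}$. Every such gap has length at most $n^{0.4}$, because lineages move only $\tilde O(n^{1/3})$ in time $n^{1/3}$. So the gap holds $O(n^{0.4})$ keys, and (F2) follows.

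The left spine consists of the keys that are older than all keys to their left. In particular it contains $P(s)=\min\zeta_s$. By (F1), for fixed $\varepsilon>0$,
$$|P(s)-v_*s|\le n^{0.52}\qquad\text{for integers }s\le(1-\varepsilon)n/v.\tag{3}$$
Let $S(u)$ be the number of spine keys in $(0,un)$. We show that $S(u)/\sqrt n\to c\sqrt u$.

**Upper bound.** Let $n^{0.6}\le y<y'\le n$. By (3), the spine keys in $[y,y']$ have age at least $\lfloor(1-\varepsilon)y/v\rfloor$. By Lemma 8, their expected number is at most
$$(1+o(1))(y'-y)\sqrt{\frac v{\pi\sigma^2(1-\varepsilon)y}} .$$
Sum over a geometric partition of ratio $1+\varepsilon$, use (F2) below $n^{0.6}$, and let $\varepsilon\to0$. This gives
$$\limsup\frac{\mathbb ES(u)}{\sqrt n}\le\int_0^u\sqrt{\frac v{\pi\sigma^2y}}\,dy=c\sqrt u.\tag{4}$$

**Lower bound.** Fix $0<u_0<u_1<u\le1$ and $\delta,\gamma>0$. Consider the times $s_i=\lfloor u_0n/v+i\delta\sqrt n\rfloor$ up to $u_1n/v$. At time $T-s_i$, start a walk from the smallest key and a lineage next to $\lceil n^{0.45}\rceil$. Call their endpoints $Z_i$ and $Z_i'$.

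As in the proof of (F1), $Z_i\le P(s_i)\le Z'_i$ w.o.p. Lemma 9, (h1) and (h2) give $\mathbb E(Z_i'-Z_i)=O(n^{0.45})$. Hence $\mathbb E|P(s_i)-Z_i|=o(\sqrt n)$.

Let $W$ be a Brownian motion of variance $2\sigma^2$ per unit time, started at $v\delta$ and absorbed at 0. By Proposition 7(b), the event
$$E_i=\{P(s_{i+1})-P(s_i)>\gamma\sqrt n\}$$
has probability $\mathbb P(W_{s_i/n}>\gamma)+o(1)$, uniformly in $i$. Also, $E_i$ and $E_j$ are asymptotically independent when $|i-j|\to\infty$. By Chebyshev's inequality,
$$\frac1{\sqrt n}\sum_i\mathbf 1_{E_i}\longrightarrow\frac1\delta\int_{u_0/v}^{u_1/v}\mathbb P(W_s>\gamma)\,ds\quad\text{in probability.}$$

Each $E_i$ that occurs gives a different spine key, and by (3) this key lies below $un$. As $\gamma\to0$ and then $\delta\to0$, the right side tends to
$$\int_{u_0/v}^{u_1/v}\frac{v\,ds}{\sqrt{\pi\sigma^2s}}=c(\sqrt{u_1}-\sqrt{u_0}).$$
Thus $S(u)/\sqrt n\ge c\sqrt u-o(1)$ in probability. Together with (4), this gives convergence in $L^1$ for each $u$. By monotonicity,
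$$\mathbb E\sup_{u\le1}\big|S(u)/\sqrt n-c\sqrt u\big|\to0.\tag{5}$$

**Distance to the spine.** For a key $y$, let $z$ be the largest spine key with $z\le y$. Then $y=z$, or $y$ lies in the right subtree of $z$. The path from $z$ to $y$ has its keys between $z$ and the next spine key, or between $z$ and $n$ if there is none.

Fix a small $\varepsilon>0$. If $y\le(1-2\varepsilon)n$, this interval has length $O(n^{0.52})$ by (3). So the path has at most $n^{0.45}$ keys, by (F2).

Otherwise the path lies in $[(1-3\varepsilon)n,n]$. Put $s=\lfloor n/(2v)\rfloor$. By Lemma 8, this region contains $O(\varepsilon\sqrt n)$ keys of $\zeta_s$ in expectation. The other keys of the path lie in one gap of $\zeta_s\cup\{n\}$, so by (F1) and (F2) there are at most $n^{0.45}$ of them.

As $\varepsilon$ is arbitrary, the largest distance to the spine has mean $o(\sqrt n)$.

The depth of $z$ is the number of spine keys greater than $y$. So (5) gives the stated estimate for $d(y)$. The remaining assertions follow because the keys are independent and uniform, and $\int_0^1(1-\sqrt y)\,dy=1/3$. ∎

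## 7. Proof of Theorem 2 for fair coins

### The Brownian constant

We use these standard facts about the Brownian web [1, 15]; see also the survey [14]. Let $\Xi_s$ be the set of positions at time 0 of coalescing standard Brownian motions started from all rational points at time $-s$.

- The sets $\Xi_s$ decrease in $s$ and have intensity $(\pi s)^{-1/2}$.
- There is a dual system of coalescing standard Brownian motions, running backwards from time 0. Let $\tau(a,b)$ be the meeting time of the dual paths from $a<b$. For fixed $a,b,s$, almost surely $\Xi_s$ meets $(a,b)$ if and only if $\tau(a,b)>s$.

Define the age $\alpha(y)$ as the supremum of the rational $s$ with $y\in\Xi_s$. The largest age in $(a,b)$ is then $\tau(a,b)$. In a finite coalescing system, mergers occur at distinct times with atomless laws. So almost surely the positive ages are distinct, and none equals a prescribed number.

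Call a point $y$ of positive age a *record* if it is older than every other point between 0 and $y$.

**Lemma 10.** *The expected number of records with age in $[1,2)$ is $\frac\kappa2\log2$.*

*Proof.* For $0<y<y'$, the interval $(y,y')$ contains a record exactly when $\tau(0,y)<\tau(y,y')$. Let $G_1,G_2$ be the two gaps between the dual paths from $0,y,y'$. Until one gap closes,
$$\big(G_1+\tfrac12G_2,\ \tfrac{\sqrt3}2G_2\big)$$
is an isotropic planar Brownian motion in a wedge of angle $\pi/3$. The side $G_2=0$ has argument 0, and the side $G_1=0$ has argument $\pi/3$. The argument is harmonic, so
$$\mathbb P\big(\tau(0,y)<\tau(y,y')\big)=\frac3\pi\arctan\frac{\sqrt3\,(y'-y)}{y+y'} .$$
Summing over finer and finer partitions shows that the positive records have intensity $\frac\kappa2\,dy/y$.

The record process is invariant in law under $(y,\alpha)\mapsto(\lambda y,\lambda^2\alpha)$. In the coordinates $(\log y,\log(\alpha/y^2))$, its intensity is therefore Lebesgue measure times a measure of total mass $\kappa/2$. For a fixed second coordinate, the condition $1\le\alpha<2$ confines $\log y$ to an interval of length $\frac12\log2$. So each side of 0 contributes $\frac\kappa4\log2$. ∎

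### One scale

Now $v_*=0$. Start a lineage at time $T-t$ next to the midpoint of an interval $I\subset(0,n)$ of length $K\sqrt t$. Lemma 9 gives
$$\mathbb P(\zeta_t\cap I=\emptyset)\le C_kK^{-k}.\tag{6}$$
This extends to bounded $t\ge1$ by monotonicity.

Let $J$ be the largest integer with $2^J\le n^2/\log n$, so that $J\sim2\log_2n$. For $0\le j<J$, let $A_j(x)$ count the nodes on the search path of $x$ with age in $[2^j,2^{j+1})$. Let $A_{-1}(x)$ count those of age less than 1, and $A_J(x)$ those of age at least $2^J$.

For $0\le j<J$, the nodes counted by $A_j(x)$ belong to $\xi_{2^j}$ and lie in the gap of $\zeta_{2^{j+1}}\cup\{0,n\}$ containing $x$. Split according to the dyadic size of this gap, and apply (6), Lemma 8 and Hölder's inequality. For $j=-1$ do the same with the set of all keys, and for $j=J$ use Lemma 8 directly. Uniformly in $x\in[0,n]$, we obtain
$$\|A_j(x)\|_k\le C_k\quad(j<J),\qquad\|A_J(x)\|_k\le C_k\sqrt{\log n}.\tag{7}$$

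Now let $x\in[\varepsilon n,(1-\varepsilon)n]$ and $t=2^j\to\infty$, with $j<J$. We claim that
$$\frac{\zeta_{st}-x}{\sigma\sqrt t}\ \Longrightarrow\ \Xi_s\tag{8}$$
as counting measures, jointly for rational $s\in[1,2]$.

Lemma 8 gives tightness. Take a subsequential limit, jointly with the walks started at the times $T-st$ from rational rescaled positions. By Proposition 7(b), these walks converge to the paths that define the sets $\Xi_s$. By Lemma 9, with probability tending to one, each corresponding lineage stays in $(0,n)$ and ends within $o(\sqrt t)$ of its walk. So the limiting counting measure dominates $\Xi_s$. By Lemma 8 and Fatou's lemma, its intensity is at most that of $\Xi_s$. The two are therefore equal, which proves (8).

Only finitely many points of $\Xi_1$ lie between the two points of $\Xi_2$ adjacent to 0, and their ages are distinct. With probability close to one, a fine finite grid of values of $s$ separates these ages and so determines which points are records. Hence $A_j(x)$ converges in law to the count in Lemma 10. By (7),
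$$\mathbb EA_j(x)\to\tfrac\kappa2\log2 .\tag{9}$$

### Summing the scales

Suppose $j\to\infty$ and $j'-j\to\infty$, with $j'<J$. The walks used at scale $2^{j'}$ have the same limit if they are stopped at time $T-2^{j+1}$. Conditionally on the past at that time, Proposition 7(b) still applies at scale $2^j$. So the two limiting families of Brownian paths are independent.

The proof of (8) identifies the limits of $A_j(x)$ and $A_{j'}(x)$ as functions of these respective families. With (7), this gives $\operatorname{Cov}(A_j(x),A_{j'}(x))\to0$.

Put $A(x)=\sum_jA_j(x)$. By (7), (9) and the covariance estimate,
$$A(x)/\log n\to\kappa\quad\text{in }L^2,\tag{10}$$
uniformly for $x\in[\varepsilon n,(1-\varepsilon)n]$. By (7), the left side is bounded in $L^2$ for all $x$.

Next we pass from points to keys. For an integer $i$, let $n_i$ be the number of keys in $[i,i+1]$ and $\alpha_i$ their largest age. Let $y$ be one of these keys. A node older than $\alpha_i$ is an ancestor of $y$ exactly when it is on the search path of $i$. Every ancestor of $y$ lies in $[i,i+1]$, or on the search path of $i$ or of $i+1$. Therefore
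$$|d(y)-A(i)|\le1+n_i+A_{-1}(i)+A_{-1}(i+1)+\sum_{j=0}^J\mathbf 1_{\{\alpha_i\ge2^j\}}\big(A_j(i)+A_j(i+1)\big).$$
Lemma 8 gives $\mathbb P(\alpha_i\ge2^j)=O(2^{-j/2})$. So the right side is bounded in $L^2$, by (7) and Hölder's inequality. For a uniformly chosen key $y$, (10) now gives
$$\mathbb E|d(y)-\kappa\log n|\le\frac1n\sum_{i=0}^{n-1}\|n_i\|_2\big(\|A(i)-\kappa\log n\|_2+O(1)\big)=o(\log n).$$
This proves the first two assertions of Theorem 2.

For the third, fix $\delta>0$. By (6), with probability $1-o(1)$, every subinterval of $(0,n)$ of length $n^{1-\delta}$ contains a key of age at least $n^{2-3\delta}$. Two random keys are farther apart than $n^{1-\delta}$ with probability $1-o(1)$. In that case all their common ancestors have age at least $n^{2-3\delta}$.

By (7) and the comparison above, a random key has $O(\delta\log n)+o(\log n)$ ancestors that old, in expectation. The exceptional event contributes $o(\log n)$, because $d(y)/\log n$ is uniformly integrable. So two random keys have $o(\log n)$ common ancestors in expectation. Hence $Y_{n,p}$ differs from the sum of the $p$ depths by $o(\log n)$ in $L^1$. ∎

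## 8. Strict alternation

Group the updates into consecutive pairs, counting back from the last update. Treat each pair as one step, and take all fixed durations to be even integers. The process is then a time-homogeneous Markov chain. The randomness of the coins was used in three places.

1. **The comparison (P).** In one step, a given key is deleted in each of the two directions with probability $1/n+O(n^{-2})$. So (P) holds for the Poisson model with $q=1/2$, with the same error bound.

2. **Lemma 6(a) and (c).** Use a step that deletes the key of $X$ and one other previously present key. Require that this other key and both inserted keys are far from $X$ and $X'$. Exchanging the two updates preserves the probability and the resulting key set, and it reverses the move of $X$. The two orders replace the two coin outcomes.

3. **The choice $v_*=0$.** Start from the stationary law and put $w=\mathbb E(X_{m+2}-X_m)$. Reflecting space and starting one update later gives the same alternating dynamics. By Lemma 5, up to negligible errors,
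$$w=-\mathbb E(X_{m+2+1/n}-X_{m+1/n}).$$
Lemma 5 also shows that the single updates following times $m$ and $m+2$ have the same mean displacement, up to a negligible error. So the right side is $-w$ up to a negligible error, and $w$ is negligible.

The rest of the proof is unchanged. This completes the proof of Theorem 2. ∎

## References

1. R. Arratia, *Coalescing Brownian motions on the line*, Ph.D. thesis, University of Wisconsin, 1979.
2. J. Culberson and P. A. Evans, *Asymmetry in binary search tree update algorithms*, technical report, University of Alberta, 1994.
3. J. Culberson and J. I. Munro, Explaining the behaviour of binary search trees under prolonged updates: a model and simulations, *Comput. J.* 32 (1989), 68–75.
4. J. Culberson and J. I. Munro, Analysis of the standard deletion algorithms in exact fit domain binary search trees, *Algorithmica* 5 (1990), 295–311.
5. J. L. Eppinger, An empirical study of insertion and deletion in binary search trees, *Comm. ACM* 26 (1983), 663–669.
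6. P. Hall and C. C. Heyde, *Martingale Limit Theory and Its Application*, Academic Press, 1980.
7. T. N. Hibbard, Some combinatorial properties of certain trees with applications to searching and sorting, *J. ACM* 9 (1962), 13–28.
8. A. T. Jonassen and D. E. Knuth, A trivial algorithm whose analysis isn't, *J. Comput. System Sci.* 16 (1978), 301–322.
9. G. D. Knott, *Deletion in binary storage trees*, Ph.D. thesis, Stanford University, 1975.
10. D. E. Knuth, *The Art of Computer Programming*, Vol. 3, 2nd ed., Addison-Wesley, 1998.
11. C. M. Newman, K. Ravishankar and R. Sun, Convergence of coalescing nonsimple random walks to the Brownian web, *Electron. J. Probab.* 10 (2005), 21–60.
12. A. Panholzer and H. Prodinger, Spanning tree size in random binary search trees, *Ann. Appl. Probab.* 14 (2004), 718–733.
13. W. Panny, Deletions in random binary search trees: a story of errors, *J. Statist. Plann. Inference* 140 (2010), 2335–2345.
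14. E. Schertzer, R. Sun and J. M. Swart, The Brownian web, the Brownian net, and their universality, in *Advances in Disordered Systems, Random Processes and Some Applications*, Cambridge University Press, 2017.
15. B. Tóth and W. Werner, The true self-repelling motion, *Probab. Theory Related Fields* 111 (1998), 375–452.
16. J. Vuillemin, A unifying look at data structures, *Comm. ACM* 23 (1980), 229–239.
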